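\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\parskip \medskipamount
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{example}[theorem]{Example}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\rel}{t_{\mathrm{rel}}}
\newcommand{\LE}{\mathrm{LE}}
\newcommand{\RLE}{\mathrm{RLE}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Ind}[1]{\mathbf{1}_{\{#1\}}}

\begin{document}

\title{A spectral characterization of mean-field behavior for uniform spanning trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
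\maketitle

\begin{abstract}
We show that the uniform spanning trees of a sequence of finite vertex-transitive graphs are mean-field if and only if the relaxation time is of smaller order than the intersection time of two independent random walks. Here mean-field means that the subtree spanned by $k$ random vertices is asymptotically a uniform binary tree, independently of where the vertices lie.

For bounded degree, the same condition implies that the rescaled tree converges to the Brownian continuum random tree in the Gromov--Hausdorff--Prokhorov topology. In particular, this holds whenever the diameter of the graph is $o(n^{1/4})$, where $n$ is the number of vertices. The convergence also holds for a class of non-transitive graphs which contains all regular expanders.
\end{abstract}

\paragraph*{Keywords:}
{\small Uniform spanning tree, continuum random tree, loop-erased random walk, intersection times, spectral gap, vertex-transitive graphs.}

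\section{Introduction}

This paper determines when the uniform spanning tree (UST) of a large vertex-transitive graph behaves like that of the complete graph.

Hermon \cite{H} studied two spectral conditions for transitive chains: that the relaxation time is negligible compared with the maximal hitting time, and that it is negligible compared with the intersection time. He proved that neither condition changes if the relaxation time is replaced by the $L_\infty$ mixing time. Together with work of Oliveira \cite{O}, this shows that the first condition implies mean-field behavior for coalescing random walks, as Aldous and Fill had conjectured. We prove that the second condition is necessary and sufficient for mean-field behavior of the UST.

Let $G=(V,E)$ be a connected regular graph on $n$ vertices and let $\pi$ be the uniform distribution on $V$. Let $P$ be the transition matrix of simple random walk. Denote the eigenvalues of $I-P$ by $0=\la_1<\la_2\le\dots\le\la_n\le2$, with eigenfunctions $f_i$ orthonormal in $L_2(\pi)$. As in \cite{H}, put
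\[
\rel:=\frac1{\la_2},\qquad
\sigma_x:=\sum_{i\ge2}\frac{f_i(x)^2}{\la_i^2},\qquad
\Q:=\sum_x\pi(x)\sigma_x=\sum_{i\ge2}\frac1{\la_i^2},
\]
and write $t_*:=\sqrt{\Q}$. Peres, Sauerwald, Sousi and Stauffer \cite{PSSS} showed that on a transitive graph the expected time until the ranges of two independent walks intersect is of order $t_*$.

We always consider a sequence of graphs with $n\to\infty$, and omit its index.\footnote{We write $a\ll b$ for $a=o(b)$, $a\lesssim b$ for $a=O(b)$, and $a\asymp b$ if $a\lesssim b\lesssim a$. Constants may depend on the sequence but not on the index. The abbreviation w.h.p.\ means with probability tending to $1$, and $O_{\P}$, $o_{\P}$ refer to bounds in probability.} The sequence is called \emph{homogeneous} if $\max_x\sigma_x\lesssim\min_x\sigma_x$. Transitive graphs are homogeneous. Since $\sigma_x\ge(n-1)/4$, so are graphs with $\max_x\sigma_x\lesssim n$, such as expanders.

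Let $T$ be the UST of $G$ and $d_T$ its graph distance. The \emph{shape} of $x_1,\dots,x_k\in V$ is the smallest subtree of $T$ containing them, with $x_j$ labelled $j$ and with unlabelled vertices of degree two suppressed. Let $\mathcal B_k$ be the set of the $(2k-5)!!$ trees whose leaves are labelled $1,\dots,k$ and whose other vertices have degree three. We say that $T$ is \emph{mean-field} if the following holds for every fixed $k\ge4$ and all $A_1,\dots,A_k\subset V$ with $\pi(A_j)\gtrsim1$: when the $x_j$ are uniform on $A_j$, independently of each other and of $T$, their shape converges in law to the uniform distribution on $\mathcal B_k$.

\begin{maintheorem}\label{thm:1}
For a homogeneous sequence of regular graphs, and in particular for every sequence of vertex-transitive graphs, the UST is mean-field if and only if
\begin{equation}\label{e:cond}
\rel\ll t_*.
\end{equation}
\end{maintheorem}

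There is no assumption on the degree. Condition \eqref{e:cond} says that the largest term of $\sum_{i\ge2}\la_i^{-2}$ is negligible compared with the sum.

\subsection{Convergence to the continuum random tree}

The UST of the complete graph, with distances divided by $\sqrt n$, converges to Aldous' Brownian continuum random tree (CRT) \cite{A2,A3}. We say that $T$ \emph{converges to the CRT} if there are deterministic numbers $L$ such that $(V,d_T/L,\pi)$ converges in law to the CRT in the Gromov--Hausdorff--Prokhorov (GHP) topology. This gives, for instance, the limit law of the diameter of $T$.

\begin{maintheorem}\label{thm:2}
Consider a sequence of vertex-transitive graphs satisfying \eqref{e:cond}. The UST converges to the CRT in each of the following cases:
\begin{itemize}
\item[(a)] the graphs have bounded degree, or are edge-transitive;
\item[(b)] $\rel\, t_*\le n^{1-\xi}$ for some fixed $\xi\in(0,1)$.
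\end{itemize}
\end{maintheorem}

\begin{maintheorem}\label{thm:3}
For a sequence of regular graphs with $\max_x\sigma_x\lesssim n$ and $\rel\ll\sqrt n$, the UST converges to the CRT, with $L\asymp\sqrt n$. In particular, this holds for all regular expanders.
\end{maintheorem}

For bounded degree, the diameter of the graph almost decides whether \eqref{e:cond} holds.

\begin{corol}\label{cor}
Consider vertex-transitive graphs of bounded degree and diameter $D$.
\begin{itemize}
\item[(i)] If $D\ll n^{1/4}$, then the UST is mean-field and converges to the CRT.
\item[(ii)] If $D\gtrsim(n\log n)^{1/4}$, then the UST is not mean-field.
\end{itemize}
\end{corol}

\begin{example}
Both thresholds for mean-field behavior are sharp. The product of the cycle $\Z_m$ with a transitive expander of bounded degree has $\rel\asymp m^2$ and $\Q\asymp n+m^4$. Here \eqref{e:cond} holds if and only if $D\ll n^{1/4}$. The torus $\Z_m^3\times\Z_w$, with $3\le w\le m$, has $\rel\asymp m^2$ and $\Q\asymp m^4+m^3w\log w$. Here \eqref{e:cond} holds if and only if $w\gg m/\log m$, that is, $D\ll(n\log n)^{1/4}$.
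\end{example}

\textbf{Earlier work:} Universality of the CRT for USTs was predicted by Aldous \cite[\S4]{A2} and by Pitman (see \cite{PR}). Peres and Revelle \cite{PR} proved convergence of finite-dimensional distributions for transitive graphs under two assumptions on the lazy walk: that $\sum_{t\le\sqrt n}(t+1)p_t(x,x)$ is bounded, and that the $L_\infty$ mixing time is at most $n^{1/2-\xi}$. Archer, Nachmias and Shalev \cite{ANS} obtained GHP convergence under the same assumptions. These imply $\Q\lesssim n$, and Theorem \ref{thm:3} removes from them both transitivity and the polynomial gap. Without transitivity, Michaeli, Nachmias and Shalev \cite{MNS} found the order of the diameter, and Archer and Shalev \cite{AS} proved GHP convergence for dense graphs.

When $\Q\gg n$, loops at many scales affect the loop-erased walk. Schweinsberg \cite{S} proved finite-dimensional convergence for $\Z_m^4$, using Lawler's estimates for $\Z^4$. Already there, distances in $T$ are much shorter than the walks that produce them. Theorems \ref{thm:1} and \ref{thm:2} cover this regime without estimates specific to any lattice.

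\subsection{Our methodology}

Following \cite{PR}, we run Wilson's algorithm with a small killing rate and cut the walks into nearly independent blocks. Hermon's spectral optimization bound is what makes the blocks nearly independent under \eqref{e:cond}. Three further ingredients let us work with no other information about the graph.

First, we do not use cut times to decouple the loop-erasures of different blocks. Instead we erase loops backwards inside each block, which preserves the law and removes the dependence on the past (Lemmas \ref{lem:rev} and \ref{lem:glue}).

Second, the $j$th sampled point can bring the spanned subtree closer to a given vertex only with probability at most $1/j$, by exchangeability. Comparing this with an intersection estimate shows that the subtree is hit quickly (Proposition \ref{p:hit}). This gives the necessity of \eqref{e:cond}, and is also the source of tightness.

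Third, let $m(t)$ be the expected length which a loop-erasure can gain in time $t$. We never compute $m(t)$. We look at the time maximizing $m(t)/t^a$ and show that this maximum could be improved unless it occurs at the top scale (Proposition \ref{p:reg}).

\subsection{Organization of the paper}

Section \ref{s:pre} contains the estimates on intersections and loop-erasures. Theorem \ref{thm:1} is proved in \S\ref{s:shape}. Theorems \ref{thm:2} and \ref{thm:3} and Corollary \ref{cor} are proved in \S\ref{s:len}. In \S\ref{s:end} we describe what remains open.

\section{Preliminaries and notation}\label{s:pre}

All walks run in continuous time at rate $1$, with heat kernel $H_t=e^{-t(I-P)}$. We write $X[u,v]$ both for the path of successive vertices visited during $[u,v]$ and for its range. The number of edges of a path $\gamma$ is $|\gamma|$, and $\tau_W$ is the hitting time of $W$. A \emph{loop of duration $v-u$} is a pair of times $u<v$ with $X_u=X_v$.

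\subsection{Mixing and intersections}

The function $\la^2e^{-\la t}$ decreases for $\la\ge2/t$. The spectral decomposition therefore gives Hermon's bound \cite[Theorem 2]{H}:
\begin{equation}\label{e:mix}
\max_{x,y}|nH_t(x,y)-1|\le\frac{\max_x\sigma_x}{\rel^2}\,e^{-t/\rel}\qquad(t\ge2\rel).
\end{equation}
Let $g_t:=\int_0^tH_u\,du$ and
\begin{equation}\label{e:b}
b_x(t):=n\sum_yg_t(x,y)^2=t^2+\sum_{i\ge2}f_i(x)^2\frac{(1-e^{-\la_it})^2}{\la_i^2}.
\end{equation}
Write $b^+(t)$ and $b^-(t)$ for the maximum and the minimum over $x$. For a homogeneous sequence,
\begin{equation}\label{e:bQ}
b^+(t)\lesssim\Q\quad(t\le t_*),\qquad b^-(t)\gtrsim\Q\quad(t\ge\rel).
\end{equation}

The next lemma follows the argument of \cite{PSSS}.

\begin{lemma}\label{lem:up}
Let $X,Y$ be independent walks, with $X_0$ arbitrary and $Y_0\sim\pi$. For $u,v\ge t>0$,
\[
\P\big(X[0,u]\cap Y[0,v]\ne\emptyset\big)\le64\,\frac{b^+(t)^2}{b^-(t)^3}\,uv.
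\]
For a homogeneous sequence and $u,v\ge\rel$, the probability is thus $\lesssim uv/\Q$.
\end{lemma}

\begin{proof}
We omit $t$ from $g_t$ and $b^\pm(t)$. Let $S_w:=n\int_0^tg(X_w,X_{w+w'})\,dw'$. Given $X_w=z$, its mean is $b_z(t)$. By Cauchy--Schwarz its second moment is at most
\[
2n^2\sum_yg(z,y)^2\sum_{y'}g(y,y')g(z,y')\le2(b^+)^2.
\]
So $S_w\ge b^-/2$ with conditional probability at least $c:=(b^-/b^+)^2/8$, by the Paley--Zygmund inequality.

Let $A:=\{X_w:w\le u,\ S_w\ge b^-/2\}$. Condition on $Y$ and stop $X$ when it hits $Y[0,v]$. This shows that $\P(A\cap Y[0,v]\ne\emptyset)$ is at least $c$ times the probability in the lemma. Next condition on $X$ and stop $Y$ when it hits $A$. This gives
\[
\tfrac12b^-\,\P(A\cap Y[0,v]\ne\emptyset)\le n\int_0^{u+t}\!\!\int_0^{v+t}\P(X_w=Y_{w'})\,dw'dw\le4uv.\qedhere
\]
\end{proof}

Let $\LE$ denote chronological loop-erasure. The following is a version of a lemma of Lyons, Peres and Schramm \cite{LPS}, with their proof.

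\begin{lemma}\label{lem:low}
Let $X,Y$ be independent walks with $X_0=x$ and $Y_0\sim\pi$. For $t>0$ and non-empty $W\subset V$,
\begin{align}
\P\big(X[0,t]\cap\LE(Y[0,t])\ne\emptyset\big)&\ge\frac{t^2}{64\,b^+(t)},\label{e:low1}\\
\P\big(X[0,\tau^X_W)\cap\LE(Y[0,\tau^Y_W])\ne\emptyset\big)&\ge\frac{t^2\,\P_x(\tau_W>2t)^2}{16\,b^+(t)}.\label{e:low2}
\end{align}
\end{lemma}

\begin{proof}
Let $R:=n\int_0^t\int_0^t\Ind{X_u=Y_v}\,du\,dv$. Ordering the times in each walk gives
\[
\E R^2\le4nt\sum_{y,z}g_t(x,y)g_t(y,z)^2\le4t^2b^+(t).
\]
Stop the walks at time $t$ for \eqref{e:low1}, and upon hitting $W$ for \eqref{e:low2}. Suppose that $X_u=Y_v$ before they are stopped, and let $\gamma:=\LE(Y[0,v])$. Let $i$ be the least index such that $X$ visits $\gamma_i$ from time $u$ on. Define $j$ likewise for $Y$ from time $v$ on. If $i\le j$, then $\gamma_i$ belongs to the final loop-erasure of $Y$, and the required intersection occurs. Let $R'\le R$ be the contribution of such pairs $(u,v)$.

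Given the two pasts, $i\le j$ has probability at least $1/2$ by symmetry. For \eqref{e:low1} this is valid when $u\le v$, since $X$ then has more time left. So $\E R'\ge t^2/4$ in that case. For \eqref{e:low2}, reversibility gives $\E R'\ge\frac12\int_0^t\int_0^t\P_x(\tau_W>u+v)\,du\,dv$. In both cases we conclude by $\P(R'>0)\ge(\E R')^2/\E R^2$.
\end{proof}

Let $\ell(t):=\E_\pi|\LE(X[0,t])|$. A stationary walk visits a given vertex by time $t$ with probability at most $(1+t)/n$. Also $\ell(t)\ge\P_\pi(X_t\ne X_0)\ge1/e$ for $t\ge1$. Hence \eqref{e:low1} implies
\begin{equation}\label{e:ell}
\ell(t)\gtrsim nt/b^+(t)\qquad(t\ge1).
\end{equation}

\subsection{Loop-erasure}

Let $\eta$ be a self-avoiding path and $X$ a walk started at its last vertex. Put $\Lambda_u:=\LE(\eta\,X[0,u])$, where juxtaposition denotes concatenation. When $X$ jumps to a vertex outside the current path, that vertex is appended, and we say it is \emph{born}. When $X$ jumps onto the path, the later vertices are deleted. The vertices of $\eta$ are born at time $0$. Define
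\[
Z[u,v]:=\max_{u\le w\le v}\#\{\text{vertices of $\Lambda_w$ born after time $u$}\},\qquad m(t):=\max_\eta\E Z[0,t].
\]
Then $Z[u,w]\le Z[u,v]+Z[v,w]$, and $Z[0,\cdot]$ increases by unit steps. So $m$ is continuous, non-decreasing and subadditive, with $\ell(t)\le m(t)\le t$ and $m(1)\ge1/2$. Apply Markov's inequality and the strong Markov property each time $Z[0,\cdot]$ reaches a multiple of $\lceil2m(t)\rceil$. For every $\eta$ this gives
\begin{equation}\label{e:tail}
\P\big(Z[0,t]\ge4j\,m(t)\big)\le2^{-j}\qquad(t\ge1,\ j\in\mathbb N).
\end{equation}

For a path $\omega$, let $\RLE(\omega)$ be obtained by reversing $\omega$, erasing loops, and reversing again. Suppose that $\omega$ starts at the last vertex of $\eta$. Let $y$ be the earliest vertex along $\eta$ that lies on $\omega$. Let $\eta^y$ be $\eta$ up to $y$, and let $\omega_y$ be $\omega$ from its first visit to $y$ onwards. Then $\LE(\eta\omega)=\eta^y\,\LE(\omega_y)$. We define
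\[
\eta*\omega:=\eta^y\,\RLE(\omega_y).
\]
The next lemma is a form of Lawler's reversibility of loop-erased walk \cite[\S7.2]{La}.

\begin{lemma}\label{lem:rev}
If $\omega=X[0,t]$, then $\eta*\omega$ and $\LE(\eta\omega)$ have the same conditional law given the range of $\omega$.
\end{lemma}

\begin{proof}
Let $A$ be the matrix with an indeterminate for each directed edge, and let $A(\gamma)$ be the product of the indeterminates along a path $\gamma$. Fix a self-avoiding $\gamma=(\gamma_0,\dots,\gamma_j)$ and let $V_i:=V\setminus\{\gamma_0,\dots,\gamma_{i-1}\}$. By Cramer's rule, the generating function of the paths with loop-erasure $\gamma$ is
\[
A(\gamma)\prod_{i=0}^j(I-A|_{V_i})^{-1}(\gamma_i,\gamma_i)=A(\gamma)\frac{\det(I-A|_{V\setminus\gamma})}{\det(I-A)}.
\]
For $\RLE$ the vertices are removed in the opposite order, and the result is the same. Thus $\LE$ and $\RLE$ are equidistributed on the paths with given endpoints and a given multiset of directed edges.

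Now condition on $\omega$ up to its first visit to $y$, and on the endpoint and the directed edges of $\omega_y$, with multiplicity. These data determine the range, and $\omega_y$ is uniform on such a class of paths.
\end{proof}

For a segment $\omega=\omega[0,r]$ of a walk, let $\hat Z$ be the process $Z$ of the time-reversal of $\omega$, with a one-vertex initial path. For $s\le r/4$, define the \emph{buffer} of $\omega$ to be $\omega[0,2s]\cup\omega[r-s,r]$, and put
\[
J(\omega):=\hat Z[0,s]+\hat Z[r-2s,r].
\]
For a stationary walk, $\E J(\omega)\le3m(s)$.

\begin{lemma}\label{lem:glue}
Suppose that $\omega$ is followed by a segment $\omega'$ and that $\omega\omega'$ has no loop of duration at least $s$. Let $v,v'\in[0,s]$. Let $\gamma$ be $\RLE(\omega[v,r])$, possibly cut short at a vertex of $\omega'$. Then $\gamma$ and $\RLE(\omega[v',r])$ differ only in vertices of the buffer, and their lengths differ by at most $J(\omega)$.
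\end{lemma}

\begin{proof}
We work in reversed time. After time $r-s$ the walk cannot return to a vertex born by time $r-2s$. So the loop-erasures at times $r-v$ and $r-v'$ agree on such vertices, and each has at most $\hat Z[r-2s,r]$ others. A vertex which lies on $\omega'$ is born before time $s$. Cutting there removes at most $\hat Z[0,s]$ edges, and only vertices born before time $s$.
\end{proof}

\subsection{Spanning trees and the CRT}\label{s:crt}

Wilson's algorithm \cite{W} generates $T$ by starting from any root and successively attaching loop-erased walks, run from vertices chosen in any order until they hit the current tree.

If there is no root and the walks are also killed at rate $q>0$, the algorithm produces a spanning forest $F_q$. Given the set $R$ of vertices at which walks were killed, $F_q$ is the UST of the graph obtained by identifying $R$ to a point. That tree is stochastically dominated by $T$ (by \cite[Theorem 6.2]{Ly}, as the star spaces are nested). So, as in \cite{PR}, we may couple them with
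\begin{equation}\label{e:dom}
F_q\subset T.
\end{equation}

For $\theta>0$ define a random metric forest $\mathcal F_{k,\theta}$ in $k$ steps. At step $j$, let $A$ be the total length so far. Take a segment with one end labelled $j$, whose length exceeds $z$ with probability
\begin{equation}\label{e:stick}
\exp\big(-(\theta+A)z-z^2/2\big).
\end{equation}
Independently, with probability $A/(A+\theta)$ glue its other end to a uniform point of the forest, and otherwise leave it unattached.

As $\theta\to0$ this converges in total variation to Aldous' line-breaking construction \cite[\S4]{A3}. In the limit the labelled points lie in one tree. Their shape is uniform on $\mathcal B_k$, and their distances are those of $k$ independent samples from the CRT.

We use the following construction of $\mathcal F_{k,\theta}$, based on the Rayleigh process of \cite{EPW}. Take $k$ time axes $[0,\infty)$ and order their disjoint union lexicographically. Take a Poisson process of intensity $1$ on the pairs $u<v$, and an independent $\mathrm{Exp}(\theta)$ killing time on each axis. To build branch $j$, move along axis $j$ at unit speed, appending the current time point to the branch. On reaching $v$, where $(u,v)$ is a Poisson point:
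\begin{itemize}
\item if $u$ is in the current branch, delete the part after $u$;
\item if $u$ is in an earlier branch, glue the current branch to $u$ and finish it;
\item otherwise do nothing.
\end{itemize}
If the killing time is reached first, the branch is left unattached.

To check the law, note that the branch is finished at rate $\theta+A$, independently of the deletions, and is glued with the correct law. Until then its length grows at unit speed and jumps to each lower level at unit rate. So the length at time $w$ exceeds $z$ with probability $e^{-z^2/2}\Ind{w>z}$, the probability that a Poisson process avoids a triangle of area $z^2/2$. This gives \eqref{e:stick}.

\begin{fact}[\cite{ALW}; see {\cite[\S6]{ANS}}]\label{f:ghp}
Suppose that for each $k$ the matrix of distances $d_T/L$ between $k$ independent uniform vertices converges in law to its CRT analog. Suppose also that for every $c>0$ the variables $\max_x1/\pi\{y:d_T(x,y)\le cL\}$ are tight. Then $(V,d_T/L,\pi)$ converges in law to the CRT in the GHP topology.
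\end{fact}

\section{Proof of Theorem \ref{thm:1}}\label{s:shape}

The sequence is homogeneous throughout this section. Let $x_1,x_2,\dots$ be independent uniform vertices, and let $T_k$ be the subtree of $T$ spanned by the first $k$ of them.

\subsection{Necessity}

The next estimate does not assume \eqref{e:cond}.

\begin{propo}\label{p:hit}
There is $k_0$, independent of $n$, such that a stationary walk independent of $T_k$ satisfies
\[
\P\big(\tau_{T_k}>k^{-1/5}t_*\big)\le k^{-3}\qquad\text{for all }k\ge k_0.
\]
\end{propo}

\begin{proof}
Let $t:=k^{-1/4}t_*$. Call $x$ \emph{slow for} $W$ if $\P_x(\tau_W>2t)>1/2$. Let $\mathcal H_i$ be generated by $x_1,\dots,x_i$ and $T_i$. Fix $x$ and $i,j\ge1$, and consider the event
\[
B:=\{d_T(x,T_{i+j})<d_T(x,T_{i+j-1})\}.
\]
For $l>i$, let $a_l$ be the distance from $x$ to the subtree spanned by $T_i$ and $x_l$. Given $T$ and $\mathcal H_i$, these variables are i.i.d. The event $B$ requires $a_{i+j}$ to be the strict minimum of $a_{i+1},\dots,a_{i+j}$. Hence $\P(B\mid\mathcal H_i)\le1/j$.

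On the other hand, continue Wilson's algorithm from $T_{i+j-1}$, first with $x_{i+j}$ and then with $x$. The event $B$ occurs if the walk from $x$ hits the new branch before $T_{i+j-1}$. By \eqref{e:low2} and \eqref{e:bQ}, if $x$ is slow for $T_{i+j-1}$ then $\P(B\mid\mathcal H_{i+j-1})\ge ck^{-1/2}$, for a constant $c>0$.

Take $j:=\lceil2\sqrt k/c\rceil$. Slowness for a set implies slowness for its subsets, so the two bounds give $\P(x\text{ is slow for }T_{i+j}\mid\mathcal H_i)\le1/2$. By iteration, $x$ is slow for $T_k$ with probability at most $2^{-\lfloor(k-1)/j\rfloor}$. Observing the stationary walk at multiples of $2t$, we get
\[
\P(\tau_{T_k}>2lt)\le l\,2^{-\lfloor(k-1)/j\rfloor}+2^{-l}.
\]
Now take $l:=\lfloor k^{1/20}/2\rfloor$.
\end{proof}

\textbf{Proof that \eqref{e:cond} is necessary:} Suppose that $T$ is mean-field and that $\rel\gtrsim t_*$ along a subsequence. The eigenfunction $f:=f_2$ satisfies $f(x)^2\le\sigma_x\la_2^2\lesssim1$, and it has mean $0$ and variance $1$. So for some constant $c>0$, both sets $A^\pm:=\{\pm f\ge c\}$ have measure at least $c$.

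Fix a large $k$. For $j\le k+1$, let $y_j$ be the vertex nearest to $x_j$, with respect to $d_T$, in the subtree spanned by the other $k$ points. Call $j$ \emph{bad} if $|f(x_j)-f(y_j)|\ge c$. By Wilson's algorithm, $(x_j,y_j)$ has the law of $(Y_0,Y_{\tau_{T_k}})$ for an independent stationary walk $Y$.

The martingale $f(Y_t)-f(Y_0)+\la_2\int_0^tf(Y_u)\,du$ has second moment $2\la_2t$. At $t=k^{-1/5}t_*$ we have $\la_2t\lesssim k^{-1/5}$. Doob's inequality and Proposition \ref{p:hit} therefore give $\P(j\text{ is bad})\le Ck^{-1/5}$, with $C$ independent of $k$.

Two leaves of a tree in $\mathcal B_{k+1}$ form a \emph{cherry} if they have a common neighbor. Distinct cherries are disjoint, and a given pair is a cherry in a fraction $1/(2k-3)$ of the trees. If $\{i,j\}$ is a cherry of the shape, then $y_i=y_j$. If in addition $x_i\in A^+$ and $x_j\in A^-$, then $i$ or $j$ is bad. Counting such cherries with the mean-field property yields
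\[
C(k+1)k^{-1/5}\ge\frac{(k+1)k\,c^2}{2k-3}-o(1),
\]
which is false for large $k$.\qed

\subsection{Sufficiency}\label{s:suff}

Assume \eqref{e:cond} and set
\begin{equation}\label{e:par}
\eps:=\frac{\rel}{t_*},\qquad\delta:=\frac1{\log(1/\eps)},\qquad s:=\sqrt\eps\,t_*,\qquad r:=\delta t_*,\qquad N:=\lceil\delta^{-5/4}\rceil.
\end{equation}
Thus $\rel\ll s\ll r\ll t_*$. By \eqref{e:mix}, for large $n$,
\begin{equation}\label{e:mix2}
\max_{x,y}|nH_t(x,y)-1|\le\eps\qquad(t\ge s/3).
\end{equation}
For independent stationary walks $X,Y$ let
\[
p:=\P\big(X[s,r]\cap\RLE(Y[s,r])\ne\emptyset\big).
\]
By reversibility and Lemmas \ref{lem:up} and \ref{lem:low}, $p\asymp\delta^2$.

Fix $k$ and $\theta>0$. Constants may depend on them. Take independent walks from $x_1,\dots,x_k$ and independent exponential killing times of rate $q:=\theta\sqrt p/r$. Divide the first $Nr$ time units of each walk into \emph{blocks} $\omega_\alpha$ of duration $r$, whether or not the algorithm uses all of them. Order the $kN$ blocks lexicographically.

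We generate the first $k$ branches of $F_q$ block by block. A block is \emph{terminal} if during it the walk is killed or hits an earlier branch. In a terminal block we erase loops chronologically until the walk stops. In any other block we replace the current path $\eta$ by $\eta*\omega_\alpha$. By Lemma \ref{lem:rev} and the Markov property, the branches have the correct law. At any stage, the \emph{piece} of a block is the surviving subpath that it contributed.

\textbf{Step 1: a good event.} Call two distinct blocks \emph{distant} unless they are consecutive blocks of one walk. Two distant blocks are \emph{linked} if their ranges meet. We claim that w.h.p.:
\begin{itemize}
\item[(G1)] no walk makes a loop of duration in $[s,2r]$ before time $Nr$;
\item[(G2)] no block meets the buffer of a distant block;
\item[(G3)] no block has two links;
\item[(G4)] each killing time falls in a block, and that block has no link.
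\end{itemize}

By \eqref{e:mix2} and Lemma \ref{lem:up}, two segments of durations $u,v\ge s/3$ meet with probability $O(uv/\Q)$, provided they belong to different walks or are at least $s/3$ apart in time. Cutting time into intervals of length $s/3$ shows that (G1) fails with probability $O(N\delta^2)$. Likewise, (G2) fails with probability $O(N^2\delta\sqrt\eps)$, and (G4) with probability $O(e^{-\theta N\sqrt p}+N\delta^2)$. All three bounds tend to $0$.

For (G3), let $\kappa_u$ be the conditional probability, given a walk $X$, that an independent stationary walk hits $X[0,u]$ by time $r$. Put $\kappa_{0-}:=0$. Summing over $u=0$ and the jump times $u\le r$ of $X$, we have
\[
\kappa_r^2\le2\sum_u(\kappa_u-\kappa_{u-})(\kappa_r-\kappa_{u-}).
\]
The last factor is at most the probability of hitting $X[u,r]$. By Lemma \ref{lem:up}, its conditional mean given $X[0,u]$ is $O(\delta^2)$. Hence
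\begin{equation}\label{e:two}
\E\kappa_r^2\lesssim\delta^4.
\end{equation}
On (G2), every link is an intersection between \emph{interiors} $\omega_\alpha[s,r]$. Distinct interiors of one walk are at least $s$ apart in time. So \eqref{e:mix2} and \eqref{e:two} bound the probability that (G2) holds and (G3) fails by $O(N^3\delta^4)=o(1)$.

\textbf{Step 2: Poisson approximation.} Let $\Gamma_\alpha:=\RLE(\omega_\alpha[s,r])$. For distant $\alpha<\beta$, let $I_{\alpha\beta}$ be the indicator that $\omega_\beta[s,r]$ meets $\Gamma_\alpha$.

By \eqref{e:mix2}, at a cost of $kN\eps=o(1)$ in total variation we may treat the interiors as i.i.d.\ stationary segments, independent of $x_1,\dots,x_k$. Then $I_{\alpha\beta}$ has mean $p$ and is independent of the family of indicators that involve neither $\alpha$ nor $\beta$. Two indicators with one common index both equal $1$ with probability $O(\delta^4)$, by \eqref{e:two}. By the Chen--Stein theorem \cite[Theorem 2]{AGG}, the family $(I_{\alpha\beta})$ is within total variation distance $O(N^3\delta^4)$ of independent Poisson variables of mean $p$.

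Place the $i$th block of walk $j$ at position $i\sqrt p$ on axis $j$. Since $N\sqrt p\to\infty$, the pairs with $I_{\alpha\beta}=1$ converge to the Poisson process of \S\ref{s:crt}. On this scale the killing times are independent $\mathrm{Exp}(\theta)$ variables.

\textbf{Step 3: the evolution of the pieces.} Assume (G1)--(G4). A non-terminal block $\alpha$ which meets no piece of a distant block can meet the current path only in the piece of its predecessor. By (G1) it does so only before time $s$. It therefore appends $\RLE(\omega_\alpha[v,r])$ for some $v\le s$. (For the first block of a walk, $v=0$.) Its successor may shorten this piece or erase it entirely. By Lemma \ref{lem:glue}, as long as the piece survives and is not hit by a distant block,
\begin{equation}\label{e:piece}
\text{it agrees with $\Gamma_\alpha$ outside the buffer, and its length is within $J(\omega_\alpha)$ of $|\Gamma_\alpha|$.}
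\end{equation}

Now suppose that block $\beta$ is run, and is linked to some $\alpha<\beta$ whose piece survives. By (G3) and (G4), neither block has another link or contains a killing time. So \eqref{e:piece} applies to $\alpha$. By (G2), $\beta$ hits the piece of $\alpha$ if and only if $I_{\alpha\beta}=1$. If it does, there are two possibilities:
\begin{itemize}
\item If $\alpha$ is in the current branch, all pieces strictly between $\alpha$ and $\beta$ are erased. The remaining pieces of $\alpha$ and $\beta$ are never hit again by a distant block.
\item If $\alpha$ is in an earlier branch, then $\beta$ is terminal, and the current branch is attached to the piece of $\alpha$.
\end{itemize}
By (G2) and (G3), the attachment vertices are distinct from one another and from the $x_j$.

These are the rules of the Poisson construction of $\mathcal F_{k,\theta}$. That construction uses finitely many points, whose coordinates are almost surely distinct. By Step 2 and Skorokhod's representation, we can therefore couple so that w.h.p.\ the following holds.
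\begin{itemize}
\item[($\star$)] The $k$ branches have the same shape as $\mathcal F_{k,\theta}$. Each edge of the shape consists of the pieces of $O_{\P}(1)$ intervals of consecutive blocks, where only part of a linked block's piece may be used. The number of these blocks, multiplied by $\sqrt p$, differs by $o_{\P}(1)$ from the length of the edge in $\mathcal F_{k,\theta}$.
\end{itemize}

\textbf{Step 4: conclusion.} Condition on $x_j\in A_j$ for all $j$. This event has probability bounded below, so (G1)--(G4) still hold w.h.p. Step 2 is unaffected, since the i.i.d.\ interiors are independent of the $x_j$. Hence ($\star$) still holds. By \eqref{e:dom}, if the $x_j$ lie in one component of $F_q$, they span the same subtree in $F_q$ and in $T$. Let $n\to\infty$ and then $\theta\to0$.\qed

\section{Lengths of loop-erased walks -- Proof of Theorems \ref{thm:2} and \ref{thm:3}}\label{s:len}

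In both theorems the sequence is homogeneous and satisfies \eqref{e:cond}. We keep the parameters \eqref{e:par}, and define
\[
r_0:=r-s,\qquad L:=\ell(r_0)/\sqrt p\asymp\ell(r_0)/\delta.
\]
Since $\Q\le n\rel^2$, we have $\eps\ge n^{-1/2}$. So $r_0\ge t_*/\log n$ for large $n$, and in particular $r_0\to\infty$. The main estimate of this section is the following.

\begin{propo}\label{p:reg}
Under the assumptions of Theorem \ref{thm:2} or Theorem \ref{thm:3}, there is a constant $a\in(0,1/2]$ such that
\[
m(t)\lesssim(t/r_0)^a\,\ell(r_0)\qquad\text{uniformly in }0<t\le r_0.
\]
\end{propo}

For a transitive graph we write $b(t):=b_x(t)$ and $h(t):=nH_t(x,x)$. Then $b(t)=\int_0^t\int_0^th(u+v)\,du\,dv$, and $h$ is decreasing. Therefore
\begin{equation}\label{e:bh}
b(t)\le nt^2,\qquad b(t)/t^2\text{ is decreasing},\qquad b'(t)\le2t\,h(t).
\end{equation}

\subsection{Heat kernel bounds}

In case (a) of Theorem \ref{thm:2} there is a constant $\Delta$ such that every orbit of the automorphism group on edges contains at least a fraction $1/\Delta$ of them. Let $\beta(\rho)$ be the size of a ball of radius $\rho$ in $G$, and let $D$ be the diameter. We use a theorem of Tessera and Tointon.

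\begin{fact}[{\cite[Corollary 1.5]{TT}}]\label{f:tt}
There is an absolute constant $C$ such that, if a vertex-transitive graph has $\beta(\rho)\le\rho^4/C$ for an integer $\rho\ge C$, then $\beta(\rho')\le C(\rho'/\rho)^3\beta(\rho)$ for all $\rho'\ge\rho$.
\end{fact}

\begin{lemma}\label{lem:hk}
For transitive graphs with $\Delta\lesssim1$ we have $\rel\lesssim D^2$ and $D^4\lesssim n+\rel^2$. Moreover,
\begin{equation}\label{e:Qup}
\Q\lesssim b(t)+n\log(e\rel/t)+\rel^2\qquad(0<t\le\rel).
\end{equation}
If \eqref{e:cond} holds, then also
\begin{equation}\label{e:hk}
t^2h(t)\lesssim n+\delta^2b(t)\qquad(0<t\le r).
\end{equation}
\end{lemma}

\begin{proof}
We count eigenvalues by the spectral embedding method of \cite{LO}. For $\la\ge\la_2$, let $\Pi$ be the orthogonal projection onto the eigenspaces with eigenvalues in $(0,\la]$, and let $M(\la)$ be its rank. By transitivity $\Pi(x,x)=\mu:=M(\la)/n$, and
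\[
\sum_yP(x,y)\big(\mu-\Pi(x,y)\big)\le\la\mu.
\]
The function $\sqrt{\mu-\Pi(x,y)}$ is an invariant pseudometric, so it is at most $\sqrt{\Delta\la\mu}$ on edges. Hence $\Pi(x,y)\ge\mu/2$ whenever $x$ and $y$ are within distance $\rho:=(2\Delta\la)^{-1/2}$.

The rows of $\Pi$ sum to zero, so $\rho<D$. In particular $\rel\lesssim D^2$. Also $\mu=\sum_y\Pi(x,y)^2\ge\beta(\rho)\mu^2/4$. Fact \ref{f:tt}, with $\rho'=D$, now gives
\[
M(\la)\le4n/\beta(\rho)\lesssim n\la^2+D^3\la^{3/2}.
\]
At radius $\lfloor D/3\rfloor$, Fact \ref{f:tt} shows that either $D^4\lesssim n$ or $\beta(D/3)\gtrsim n$. In the first case $D^3\la^{3/2}\lesssim D^4\la^2\lesssim n\la^2$. In the second case the distance from a fixed vertex has variance $\gtrsim D^2$ and Dirichlet form at most $1/2$, so $D^2\lesssim\rel$. Thus $D^4\lesssim n+\rel^2$ and
\begin{equation}\label{e:weyl}
M(\la)\lesssim n\la^2+(\la\rel)^{3/2}.
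\end{equation}

By \eqref{e:b}, the eigenvalues above $1/t$ contribute $O(b(t))$ to $\Q$. Summing \eqref{e:weyl} over dyadic intervals for the remaining eigenvalues gives \eqref{e:Qup}.

Finally, $h(t)=1+\int_{\la_2}^\infty te^{-\la t}M(\la)\,d\la$, and so
\[
t^2h(t)\lesssim n+\rel^2\sqrt{t/\rel}+t^2.
\]
For $\rel\le t\le r$ this is $\lesssim n+\delta^2\Q$, and \eqref{e:bQ} applies. For $t\le\rel$, combining \eqref{e:Qup} with $\rel^2=\eps^2\Q$ gives $\rel^2\lesssim\eps^2\big(b(t)+n\log(e\rel/t)\big)$. Hence $t^2h(t)\lesssim n+\eps^2b(t)$.
\end{proof}

\subsection{Growth of loop-erasures}

In this subsection the graphs are transitive, except where Theorem \ref{thm:3} is mentioned. Call a sequence of times $t\to\infty$ \emph{loop-free} if, for each fixed $K$, w.h.p.\ $X[0,Kt]$ has no loop of duration at least $t/K$.

By Lemma \ref{lem:up}, two segments of duration $u$ which are at least $u$ apart in time meet with probability at most $64u^2h(u)/b(u)$. So $t\to\infty$ is loop-free provided that
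\begin{equation}\label{e:free}
t^2h(ct)\ll b(ct)\qquad\text{for every fixed }c\in(0,1).
\end{equation}
For example, $r_0$ is loop-free by \eqref{e:mix2} and \eqref{e:bQ}.

The next lemma turns polynomial growth below a loop-free time into linear growth above it.

\begin{lemma}\label{lem:boot}
Let $t$ be loop-free, and suppose that $m(t')\le A(t'/t)^am(t)$ for all $t'\le t$, where $A,a>0$ are fixed. There is $c=c(A,a)>0$ such that, for every fixed integer $K\ge1$ and all large $n$,
\[
\ell(Kt)\ge cK\,m(t).
\]
\end{lemma}

\begin{proof}
Write $m:=m(t)$. Let $M$ be a large fixed integer and put $w:=t/M$. Let $Z^*:=\max_{0\le j<M}Z[jw,(j+2)w]$. By \eqref{e:tail} and the hypothesis, if $M$ is large in terms of $A$ and $a$, then for every initial path
\begin{equation}\label{e:Zstar}
\P(Z^*\ge m/8)\le M^{-2}.
\end{equation}

Take an initial path $\eta$ attaining the maximum in the definition of $m$. By \eqref{e:tail} and Paley--Zygmund, $\P(Z[0,t]\ge m/2)\ge c_1$ for an absolute constant $c_1>0$. Let $U_j$ be the number of vertices of $\Lambda_{jw}$ born after time $0$. Since $Z[0,t]\le\max_{j<M}U_j+Z^*$, there is some $j<M$ with $\P(U_j\ge m/4)\ge c_1/(2M)$.

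Let $\omega:=X[0,jw]$. In the notation of Lemma \ref{lem:rev}, $U_j=|\LE(\omega_y)|$. This has the law of $|\RLE(\omega_y)|$, which is at most $\hat Z[0,jw]$. By transitivity and reversibility, $\hat Z[0,jw]$ has the law of $Z[0,jw]$ for a one-vertex initial path. So, for a one-vertex initial path,
\[
\P\big(\max_{u\le t}|\Lambda_u|\ge m/4\big)\ge c_1/(2M).
\]
If there is no loop of duration at least $w$, a vertex which survives for time $w$ after its birth survives until time $t$. Then $|\Lambda_t|\ge\max_{u\le t}|\Lambda_u|-Z^*$. By \eqref{e:Zstar},
\[
\P(|\Lambda_t|\ge m/8)\ge c_1/(2M)-M^{-2}-o(1).
\]
Thus $\ell(t)\ge2cm$ for large $n$, for some $c=c(A,a)>0$.

Now cut a stationary walk into $K$ blocks of duration $t$ and combine them successively using $*$. By Lemma \ref{lem:rev}, the result has mean length $\ell(Kt)$. Apply Lemma \ref{lem:glue} with $t$ in place of $r$ and $t/M'$ in place of $s$. Here $M'\ge4$ is fixed and so large that $3m(t/M')\le cm/2$.

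W.h.p.\ each block $\omega$ contributes at least $|\RLE(\omega)|-J(\omega)$ edges. By \eqref{e:tail}, $\E|\RLE(\omega)|^2\lesssim m^2$, so the exceptional event costs $o(m)$ in expectation. Therefore $\ell(Kt)\ge K(\ell(t)-cm/2)-o(m)\ge cKm$.
\end{proof}

\textbf{Proof of Proposition \ref{p:reg}:} In the setting of Theorem \ref{thm:3}, \eqref{e:ell} gives $\ell(r_0)\gtrsim r_0$, while $m(t)\le t$. This proves the proposition, and also shows that $L\asymp\sqrt n$.

For Theorem \ref{thm:2}, take $a:=1/2$ in case (a) and $a:=\xi/4$ in case (b). Let $v$ maximize $m(t)/t^a$ over $0<t\le r_0$. Since $m(t)\le t$ and $m(1)\ge1/2$, the maximizer exists and $v\ge1/4$.

It suffices to show that $v\gtrsim r_0$. Indeed, then $m(t)\lesssim(t/r_0)^am(r_0)$ for all $t\le r_0$, and Lemma \ref{lem:boot} with $K=1$ gives $m(r_0)\lesssim\ell(r_0)$.

Suppose instead that $v\ll r_0$ along a subsequence. By maximality, for each fixed $K\ge1$ and all large $n$,
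\begin{equation}\label{e:max}
\ell(Kv)\le m(Kv)\le K^am(v).
\end{equation}
The growth hypothesis of Lemma \ref{lem:boot} holds at $v$ with $A=1$. So \eqref{e:max} implies that $v$ is not loop-free along any further subsequence.

\emph{Case (b).} Here $r_0\le t_*\le2n$. By \eqref{e:ell} and \eqref{e:bQ},
\[
v^{1-a}\ge\frac{m(v)}{v^a}\ge\frac{m(r_0)}{r_0^a}\gtrsim\frac{n^{1-a}}{t_*\log n}\gtrsim n^{\xi/2}\rel.
\]
Hence for every fixed $c>0$ we have $h(cv)\le1+ne^{-cv/\rel}\le2$ for large $n$, and $b(cv)\gtrsim\Q\gg v^2$. By \eqref{e:free}, $v$ is loop-free, a contradiction.

\emph{Case (a).} Passing to a subsequence, either $b(v)\gg n$ or $b(v)\lesssim n$.

If $b(v)\gg n$, then \eqref{e:bh} gives $v\to\infty$ and $b(cv)\gg n$ for every fixed $c\in(0,1)$. By \eqref{e:hk} and \eqref{e:free}, $v$ is loop-free, a contradiction.

If $b(v)\lesssim n$, then for fixed $K\ge4$, \eqref{e:bh} and \eqref{e:hk} give
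\[
b(Kv)\le b(v)+C\big(n+\delta^2b(Kv)\big)\log K.
\]
So $b(Kv)\le C'n\log K$ for large $n$, with $C'$ independent of $K$. By \eqref{e:ell}, $\ell(Kv)\ge c'Kv/\log K\ge c'K\,m(v)/\log K$, with $c'>0$ independent of $K$. For large $K$ this contradicts \eqref{e:max}.\qed

\subsection{Convergence of the metric}

\textbf{Proof of Theorems \ref{thm:2} and \ref{thm:3}:} We verify the two hypotheses of Fact \ref{f:ghp}.

\emph{Distances between sampled points.} Return to the coupling of \S\ref{s:suff}, and write $\bar\ell:=\ell(r_0)\asymp\delta L$. By Proposition \ref{p:reg} and subadditivity, $m(r)\lesssim\bar\ell$. We claim that the length of each edge of the shape equals $\bar\ell$ times its number of blocks, up to $o_{\P}(L)$. There are three errors to bound.

First, consider the linked blocks and the terminal blocks. Their number is $O_{\P}(N^2\delta^2)=O_{\P}(\delta^{-1/2})$. The length of the piece of a non-terminal block is at most $\hat Z[0,r]$ for that block. For a terminal block it is at most $Z[0,r]$, with the current path as initial path. By \eqref{e:tail} and a union bound over all blocks, these variables are simultaneously $O_{\P}(\bar\ell\log N)$. The total error is $O_{\P}(\delta^{1/2}L\log N)=o_{\P}(L)$.

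Second, for the other surviving blocks, \eqref{e:piece} lets us replace the length of the piece by $|\Gamma_\alpha|$. The total error is at most $\sum_\alpha J(\omega_\alpha)$. Its mean is at most
\[
3kN\,m(s)\lesssim N(\sqrt\eps/\delta)^a\,\bar\ell=o(L).
\]

Third, under the coupling of Step 2 the variables $|\Gamma_\alpha|$ are i.i.d., with mean $\bar\ell$ and, by \eqref{e:tail}, variance $O(\bar\ell^{\,2})$. By Kolmogorov's maximal inequality, their sums over all intervals of blocks are simultaneously within $O_{\P}(\sqrt N\,\bar\ell)=o_{\P}(L)$ of their means.

This proves the claim. Since $L=\bar\ell/\sqrt p$, ($\star$) shows that the edge lengths divided by $L$ converge to those of $\mathcal F_{k,\theta}$. Note that $L$ depends on neither $k$ nor $\theta$. Using \eqref{e:dom} and letting $\theta\to0$ gives the first hypothesis.

\emph{Masses of balls.} Proposition \ref{p:reg} for $t\le r_0$, and subadditivity for $t\ge r_0$, give
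\[
m(t)\lesssim(t/t_*)^aL\qquad(t\le t_*).
\]
Let $k_0\le k\le n^2$. Then $t:=k^{-1/5}t_*\ge1$ for large $n$. For $i>k$, Wilson's algorithm, Proposition \ref{p:hit} and \eqref{e:tail} give
\[
\P\big(d_T(x_i,T_k)>CLk^{-a/5}\log k\big)\le2k^{-3},
\]
with $C$ independent of $k$. So, except with probability $2k^{-2}$, every vertex of $T_{2k}$ is within distance $CLk^{-a/5}\log k$ of $T_k$. Sum this over $k,2k,4k,\dots$ up to $n^2$, and note that $T_{n^2}=T$ w.h.p. We obtain
\begin{equation}\label{e:net}
\lim_{k\to\infty}\limsup_{n\to\infty}\P\big(\max_xd_T(x,T_k)>cL/2\big)=0\qquad\text{for every }c>0.
\end{equation}

Fix $c,\zeta>0$, and choose $k$ so that the $\limsup$ in \eqref{e:net} is less than $\zeta$. Regard $T_k$ as a real tree. For $K\ge k$, the largest distance from a point of $T_k$ to $\{x_1,\dots,x_K\}$ is a continuous function of the distances between $x_1,\dots,x_K$. Independent samples are almost surely dense in the compact CRT. So by the first hypothesis there is $K$ such that, for large $n$, with probability at least $1-2\zeta$ every vertex of $T$ is within distance $cL$ of $\{x_1,\dots,x_K\}$.

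If some ball of $T$ of radius $cL$ has mass less than $1/(2K)$, then given $T$ all $K$ samples miss it with probability at least $1/2$. Hence such a ball exists with probability at most $4\zeta$. This is the second hypothesis.\qed

\textbf{Proof of Corollary \ref{cor}:} If $D\ll n^{1/4}$, then Lemma \ref{lem:hk} gives $\rel^2\lesssim D^4\ll n\lesssim\Q$. So Theorems \ref{thm:1} and \ref{thm:2} apply.

Conversely, \eqref{e:Qup} with $t=1/2$ gives $\Q\lesssim n\log n+\rel^2$. If the UST is mean-field, then $\rel^2\ll\Q$ by Theorem \ref{thm:1}, and so $\rel^2\ll n\log n$. Hence $D^4\lesssim n+\rel^2\ll n\log n$.\qed

\section{Concluding remarks}\label{s:end}

\textbf{Unbounded degree:} Theorem \ref{thm:1} covers all vertex-transitive graphs, but we have not proved convergence of the metric in that generality. Assumptions (a) and (b) of Theorem \ref{thm:2} are used only in Proposition \ref{p:reg}. Without them, the walk may behave in a low-dimensional way over a long range of times below $\rel$, and Lemma \ref{lem:boot} does not apply at such times.

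\begin{problem}
Does \eqref{e:cond} imply that the UST converges to the CRT for every sequence of vertex-transitive graphs?
\end{problem}

\textbf{The converse:} When \eqref{e:cond} fails, our proof shows that the tree retains information about the positions of the sampled vertices in $G$. It does not compare the law of the abstract metric space with that of the CRT.

\begin{problem}
Can the USTs of a sequence of vertex-transitive graphs with $\rel\asymp t_*$ converge to the CRT?
\end{problem}

\end{document}
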